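\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{THM}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\amod}{\mathscr{M}}
\newcommand{\unst}{\mathscr{U}}
\newcommand{\R}{\mathscr{R}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\dcx}{\mathfrak{D}}
\newcommand{\eu}{\mathfrak{e}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ov}{\overline}

\title[Destabilization and the Lannes--Zarati homomorphism]{On the derived
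functors of destabilization and the Lannes--Zarati homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Powell's chain complex for the derived functors of destabilization is used to
determine, at every prime, the image of these functors in the homology of the
Steenrod algebra, in the range calculated by Lannes and Zarati and in each
homological degree $s\geq 3$. It follows that the Lannes--Zarati homomorphism
vanishes in positive stems for the cohomology of any space, which proves the
algebraic spherical class conjecture. The same holds for all unstable modules
unless $p=2$ and $s=3$, where a counterexample is given.
\end{abstract}

\maketitle

\section{Introduction}

Let $\amod$ be the category of modules over the mod $p$ Steenrod algebra $\A$,
let $\unst$ be the subcategory of unstable modules, and let $\D_s$ be the left
derived functors of the destabilization $\D:\amod\to\unst$. The main theorem of
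Powell \cite{P} (see \cite{P2} for $p=2$) identifies $\D_sN$ with the homology of
a chain complex $\dcx_\bullet N$ built from the Singer functors $\R_s$. It
contains the isomorphism $\D_s(\Sigma^{1-s}M)\cong\Sigma\R_sM$, for $M$ unstable,
of Lannes and Zarati \cite{LZ,Z}.

That theorem leaves open how much of $\D_s$ survives in the homology of $\A$.
Passage to indecomposables gives a natural map
\[
 \ell_s^M:(\R_sM)^n\longrightarrow \Tor^\A_{s,s+n}(\F_p,M).
\]
Its dual is the Lannes--Zarati homomorphism, the algebraic approximation to the
Hurewicz map of $QX$ when $M=\tilde H^*(X)$.

The algebraic spherical class conjecture of Hung \cite{H1} asserts that
$\ell_s^{\F_2}$ is zero for $s\geq3$ and $n>0$. It was extended to all unstable
modules in \cite{HT} (see \cite[Conjecture 2]{HP}) and to odd primes by Chon and
Nhu \cite[Conjecture 1.1]{CN}. Using calculations of the cohomology of $\A$, it
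has been verified for $M=\F_2$ and $s\leq5$ \cite{H1,H2,HQT}, for
$M=\tilde H^*(B\mathbb{Z}/2)$ and $s\leq 4$ \cite{HT}, and for $M=\F_p$ and $s=3$
\cite{CN}. For $p=2$, Hung and Powell \cite{HP} proved the weak form, which is
vanishing on the image of Singer's transfer. Curtis's conjecture, the
corresponding topological statement for $S^0$ at the prime two, is proved in the
recent preprint \cite{O}; it concerns homotopy classes, whereas the algebraic
conjecture concerns the whole Adams $E_2$-term.

This paper strengthens Powell's theorem by determining the image of $\ell_s^M$.
Write $\beta=Sq^1$ and $P_0x=Sq^{|x|}x$ if $p=2$. If $p$ is odd, put
$P_0x=P^{|x|/2}x$ for $|x|$ even and $P_0x=0$ otherwise. For $x$ in an unstable
module $M$ and $s>0$, there is a class
\[
 b_s(x):=[\beta|\cdots|\beta]\,P_0^sx\ \in\ \Tor_s^\A(\F_p,M),
\]
written in the bar construction.

\begin{THM}\label{THM:image}
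Let $p$ be any prime.
\begin{enumerate}
\item For $N\in\amod$ with free resolution $F_\bullet$, the complex
$\dcx_\bullet N$ is naturally isomorphic to $\D F_\bullet$ in the derived
category of $\amod$, compatibly with the canonical maps from $N$.
\item For $M\in\unst$ and $s\geq3$, the image of the resulting map
\[
 \ell_s^M:\Sigma^{s-1}H_s(\dcx_\bullet\Sigma^{1-s}M)\longrightarrow
 \Tor^\A_s(\F_p,M)
\]
is precisely $\{b_s(x)\mid x\in M\}$.
\end{enumerate}
\end{THM}

The first statement is a formal refinement of \cite[Theorem 1]{P}, from which it
is deduced; the substance is in the second. An analysis of the classes $b_s(x)$
then settles the conjectures.

\begin{THM}\label{THM:vanishing}
Let $M\in\unst$, $s\geq3$ and $n>0$.
\begin{enumerate}
\item The map $\ell_s^M$ is zero in degree $n$, except possibly when $p=2$, $s=3$
and $n=8(2^j-1)$ for some $j$.
\item There is no exception if $M$ is an unstable algebra, with or without unit.
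In particular, there is none for $M=\F_p$ or $M=\tilde H^*(X)$.
\item For $p=2$ and $M=F(1)$, the free unstable module on a class of degree one,
$\ell_3^M$ is non-zero in degree $8$.
\end{enumerate}
\end{THM}

Thus Hung's original conjecture holds, as does the conjecture of Chon and Nhu at
every odd prime. At the prime two, vanishing in positive stems holds for all
unstable modules if and only if $s\geq4$. (For $s=1,2$, the classes $h_i$ and
$h_i^2$ are detected \cite{LZ}.)

\bigskip
\noindent{\bf Outline of the proof:}
By Theorem \ref{THM:image}(1), a functional $z$ on $\Tor_s^\A(\F_p,M)$ induces
functionals $z_k$ on $\Tor_{s-k}^\A(\F_p,\Sigma^k\R_kM)$, with $z_0=z$ and
$z_s=z\ell_s^M$. Once $\ell_s^{\Sigma M}$ is known to vanish, $z_s$ is governed by
the values of $z_{s-1}$ on the classes $H(y)$ which record the instability
relations of the elements $y\in\R_{s-1}M$. For $|y|$ even, $H(y)$ is a Bockstein
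class, which can be moved down the complex to give $b_s(x)$ or zero. For $|y|$
odd, $H(y)$ is shown to vanish, after changing $y$ by a decomposable, by descent
along the Cartier operator.

Passing to the last suspension on which a class is non-zero, and obstructing the
resulting extension by Cartier descent and an injectivity statement for $\Tor$,
is also the strategy of \cite{O}. There $p=2$, the modules are
$\R_k\Sigma^n\F_2$, and the extension comes from a mapping cone. Here it comes
from the chain complex, and the descent is carried out at all primes and with
arbitrary coefficients, whose own homology must be controlled. The Cartier
operator is dual to the power operation used in \cite{H1,CN}, and the action of
Milnor primitives on Singer functors is exploited in \cite{HP}. The classes
$b_s(x)$ are treated by Wood's conjugation argument \cite{W}.

\bigskip
\noindent{\bf Organization of the paper:}
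Section \ref{sect:prelim} gives background. The descent is prepared in Section
\ref{sect:N} and carried out in Section \ref{sect:H}. The functionals $z_k$ are
studied in Section \ref{sect:complex}, and the main results are proved in Section
\ref{sect:main}.

\section{Preliminaries}\label{sect:prelim}

For a connected algebra $B$ with augmentation ideal $\ov B$, write $\Tor^B_*(N)$
for $\Tor_*^B(\F_p,N)$, where $N$ is a module or a chain complex of modules. For
a module, $\Tor_1^B(N)$ is the kernel of $\ov B\otimes_BN\to N$, and the elements
of $\ov BN$ are called decomposable. The bar chain $[\beta|\cdots|\beta]w$ of
length $j$ is abbreviated to $[\beta]^jw$. The general reference for unstable
modules is \cite{S}.

\subsection{Reduced powers}

Let $\PP$ be the algebra of reduced powers if $p$ is odd; if $p=2$, let $\PP=\A$
and $P^i=Sq^i$. Modules over $\PP$ are graded by a \emph{weight} $\|x\|$, which
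$P^i$ raises by $i(p-1)$ and $\Sigma$ raises by one. Such a module is unstable if
$P^ix=0$ for $i>\|x\|$. For $p$ odd and $\eta\in\{0,1\}$, an unstable $\A$-module
$M$ gives an unstable $\PP$-module $M_\eta$, with $M^{2m+\eta}$ in weight $m$.

Let $P(R)$ denote the Milnor basis and put $|R|=\sum r_i$. The free unstable
$\PP$-module $G(m)$ on a class $\iota$ of weight $m$ has basis $P(R)\iota$, for
$|R|\leq m$. It is the submodule of $\F_p[X_1,\dots,X_m]$ generated by
$X_1\cdots X_m$, where $\|X_i\|=1$.

Write $\epsilon_i$ for the $i$th unit sequence and $\delta_i=P(\epsilon_i)$; this
acts as the derivation $X\mapsto X^{p^i}$. Milnor's product formula \cite{Mi}
gives
\begin{align}
 \delta_iP(R)&=(r_i+1)P(R+\epsilon_i),\label{eq:m1}\\
 P^n\delta_i&=\delta_iP^n+\delta_{i+1}P^{n-p^i},\label{eq:m2}\\
 P^pP^{n-p}&=\textstyle\binom npP^n+\delta_2P^{n-p-1}.\label{eq:m3}
\end{align}
The $\delta_i$ generate a normal sub Hopf algebra
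$\E=\F_p[\delta_1,\delta_2,\dots]/(\delta_i^p)$. The quotient $\PP/\!/\E$
identifies with $\PP$ by the map $\theta\mapsto\theta'$ which sends $P(pR)$ to
$P(R)$ and the other basis elements to zero. Let $\E_k\subset\E$ be generated by
$\delta_1,\dots,\delta_k$.

\begin{lemma}\label{lem:G}
The group $\Tor_1^\E(G(m))$ is concentrated in weights $\equiv-1\pmod p$.
\end{lemma}

\begin{proof}
Grade the free $\E$-module $\PP\iota$ by $|R|$, and let $B$ be the part with
$|R|>m$. The group in question is $(B\cap\ov\E\PP\iota)/\ov\E B$. By
\eqref{eq:m1}, each $\delta_i$ raises $|R|$ by exactly one, so this group is
concentrated in $|R|=m+1$. Finally, $\|P(R)\iota\|\equiv m-|R|\pmod p$.
\end{proof}

\subsection{Invariants and total powers}

Let $V_k=(\mathbb{Z}/p)^k$ and let $S=\F_p[t_1,\dots,t_k]$ be the polynomial part
of $H^*(BV_k)$, with $\|t_i\|=1$. Put
\[
 f(X)=\prod_{v\in\langle t_1,\dots,t_k\rangle}(X-v)=\sum_{j=0}^ka_jX^{p^j},
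 \qquad L=\det\big(t_j^{p^{i-1}}\big)_{1\leq i,j\leq k}.
\]
Then $a_k=1$, $\|a_j\|=p^k-p^j$ and $L^{p-1}=\pm a_0$. Up to a scalar, $L$ is the
product of one non-zero linear form from each line. The Dickson algebra is
$I_k=\F_p[a_0,\dots,a_{k-1}]$.

If $M$ is a $\PP$-module with $\Sigma M$ unstable and $x\in M$, set
\begin{equation}\label{eq:tau}
 \tau_k(x)=\sum_{R=(r_1,\dots,r_k)}
 a_0^{\|x\|-|R|}a_1^{r_1}\cdots a_k^{r_k}\otimes P(R)x
 \ \in\ S[a_0^{-1}]\otimes M.
\end{equation}
This is natural and multiplicative, with $\tau_k(X)=f(X)$ and
$\tau_k(\Sigma x)=a_0\Sigma\tau_k(x)$. Identities involving $\tau_k(x)$ can
therefore be checked on $x=X_1\cdots X_m$.

Let $M\in\unst$. The Singer construction $\R_kM\subset H^*(BV_k)\otimes M$ has the
following description in terms of the total power $\St_k$. For $p=2$, one has
$\St_k=\tau_k$ and $\R_kM=I_k\St_k(M)$.

For $p$ odd, let $u_i$ be the exterior generators, with $\beta u_i=t_i$. Put
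$\eu=L^{(p-1)/2}$. For $0\leq j<k$, let $\tilde M_j$ be $L^{(p-3)/2}$ times the
determinant with rows $(u_1,\dots,u_k)$ and $(t_1^{p^l},\dots,t_k^{p^l})$, where
$0\leq l<k$ and $l\neq j$. By \cite[Sections 6 and 7]{P}, $\R_kM$ is spanned by the
elements
\begin{equation}\label{eq:span}
 \eu^i\tilde M_J\,g\,\St_k(x),\qquad i\in\{0,1\},\quad g\in I_k,\quad
 i+\#J+|x|\text{ even},
\end{equation}
where $\tilde M_J=\prod_{j\in J}\tilde M_j$. The degree of such an element has
the parity of $i$. Let $Q_0=\beta,Q_1,\dots$ denote the Milnor operations.

\begin{lemma}\label{lem:mui}
Let $p$ be odd, $x\in M_\eta$ and $0\leq i,j<k$.
\begin{enumerate}
\item $Q_i\tilde M_j$ is $\pm\eu$ if $i=j$ and is zero otherwise; also
$Q_i\St_k(x)=0$.
\item $\tilde M_0\cdots\tilde M_{k-1}=\pm u_1\cdots u_k\,\eu^kL^{-1}$.
\item $\St_k(x)\equiv\pm\eu^\eta\tau_k(x)$ modulo $(u_1,\dots,u_k)$.
\end{enumerate}
\end{lemma}

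\begin{proof}
The operation $Q_i$ kills $S$ and replaces the row $(u_l)$ by $(t_l^{p^i})$, which
gives $Q_i\tilde M_j$. Statement (2) is the formula for the determinant of an
adjugate matrix.

One has $\St_k(x)=\pm\eu^{|x|}S_k(x)$, where the stable total power $S_k$ is natural
and multiplicative. Free unstable modules embed in products of modules
$H^*(BV)$, so the other statements need only be checked on the generators $U$
and $X=\beta U$ of $H^*(BV_1)$. For these, $S_k(X)=f(X)/a_0$, and $S_k(U)$ is
$\pm L^{-1}$ times the determinant with rows $(u_1,\dots,u_k,U)$ and
$(t_1^{p^l},\dots,t_k^{p^l},X^{p^l})$, $0\leq l<k$, the coefficient of $U$ being
one \cite{Mu}. Both are killed by $Q_i$, and $S_k(U)\equiv U$ modulo
$(u_1,\dots,u_k)$.
\end{proof}

\subsection{Powell's complex}\label{subsect:powell}

The following results are used; see \cite[Sections 6 and 8--11]{P} for $p$ odd
and \cite{P2} for $p=2$.
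\begin{itemize}
\item The functor $\dcx_\bullet$ is exact, with
$\dcx_kN=\Sigma\R_k\Sigma^{k-1}N$ and $\dcx_0N=N$. Naturally,
$H_k(\dcx_\bullet N)\cong\D_kN$; for $k=0$ this is the quotient $\D N$ of $N$.
\item There is a natural inclusion of complexes
$\Sigma^{-1}\dcx_\bullet\Sigma N\subset\dcx_\bullet N$, which is the identity in
homological degree zero.
\item For $M$ unstable, the differential $d:\R_kM\to\R_{k-1}\Sigma^{-1}M$ is zero.
\item Let $\Gamma_k=H^*(BV_k)^{GL_k}[a_0^{-1}]$. If $N$ is an iterated desuspension
of an unstable module, the differential on $\R_kN\subset\Gamma_k\otimes N$ is
induced by $(1\otimes\partial)\psi$. Here
$\psi:\Gamma_k\to\Gamma_{k-1}\otimes\Gamma_1$ is the multiplicative coproduct of
\cite{Si,HS}, and $\partial:\Gamma_1\to\Sigma^{-1}\F_p$ is the residue.
\end{itemize}

For $k>0$, put $\omega_k=\tilde M_0/\eu$ if $p$ is odd and $\omega_k=a_1/a_0$ if
$p=2$, so that $\beta\omega_k=1$. Write $\res$ for restriction from $V_k$ to
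$V_{k-1}$.

\begin{lemma}\label{lem:residue}
For $M\in\unst$ and $w\in\R_kM\cap(I_k\otimes M)$, the element $\omega_kw$ lies in
$\Sigma\R_k\Sigma^{-1}M$, and $d(\omega_kw)=\pm\res(w)$ up to suspension.
\end{lemma}

\begin{proof}
For $p=2$, $\Sigma\R_k\Sigma^{-1}M=a_0^{-1}\R_kM$. For $p$ odd it is spanned by the
elements \eqref{eq:span} with $i\in\{-1,0\}$. This gives the first statement.

The formulae for $\psi$ (\cite{Si}, \cite[Section 11.1]{P}) give
$\psi\omega_k=\omega_{k-1}\otimes1+1\otimes\omega_1$, where $\omega_0=0$, and
$\psi g\in\res(g)\otimes1+I_{k-1}\otimes\ov{I_1}$ for $g\in I_k$. The residue sends
$\omega_1$ to the generator and kills all classes of non-negative degree.
\end{proof}

\section{The functors $\N_e$}\label{sect:N}

Fix $k\geq2$ and write $\tau=\tau_k$. In this section, $M$ is a $\PP$-module such
that $\Sigma M$ is unstable. Congruences between integers are modulo $p$.

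\subsection{First properties}

\begin{definition}
For $x\in M$ and
$\gamma=(\gamma_0,\dots,\gamma_{k-1})\in\mathbb{Z}\times\mathbb{Z}_{>0}^{k-1}$, put
\[
 \mu(x)=\|x\|-k+1,\qquad
 \langle\gamma,x\rangle=
 L^{-1}a_0^{\gamma_0}a_1^{\gamma_1-1}\cdots a_{k-1}^{\gamma_{k-1}-1}\tau(x).
\]
Call $\gamma_0$ the \emph{level} of this element. Let
$\N_eM=L^{-1}a_0^eI_k\tau(M)$ be the span of the elements of level at least $e$,
and let $\N M=\bigcup_e\N_eM$.
\end{definition}

By the triangular form of \eqref{eq:tau}, the $\langle\gamma,x\rangle$ are linearly
independent as $x$ runs through a homogeneous basis. Thus $\N_e$ is exact and
$\N M$ is graded by level. Weights are given by
\begin{equation}\label{eq:weight}
 \|\langle\gamma,x\rangle\|+1=\sum_j\gamma_j(p^k-p^j)+p^k\mu(x)\equiv-\gamma_0.
\end{equation}
A weight is called \emph{critical} if it is $\equiv-1$. Critical weights
correspond to levels divisible by $p$.

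\begin{lemma}\label{lem:stable}
Each $\N_eM$ is a sub $\PP$-module of $S[a_0^{-1}]\otimes M$, and
$\Sigma\N_{e+1}M=\N_e\Sigma M$. If $M$ is unstable, so is $\N_1M$.
\end{lemma}

\begin{proof}
Let $P=\sum P^i$. The polynomial $P(f(X))\in I_k[X]$ is additive and vanishes on
all linear forms, so division by $f$ expresses it as
$\sum g_if(X)^{p^i}=\sum g_i\tau(X^{p^i})$ with $g_i\in I_k$. Taking products,
$P\tau(x)=\sum_R g_0^{m-|R|}g_1^{r_1}g_2^{r_2}\cdots\tau(P(R)x)$ for
$x=X_1\cdots X_m$. Hence $I_k\tau(M)$ is stable under $\PP$ when $M$ is unstable.
Since $P(L)\in LI_k$, so is its product with any integer power of $L$. The
remaining statements follow from $\tau(\Sigma x)=a_0\Sigma\tau(x)$ and $a_0/L\in S$.
\end{proof}

\subsection{Homology over $\E$}

For $l\geq1$, define the operator
$\tilde\delta_l=\sum_{j=0}^ka_j^{p^l}\delta_{j+l}$ on $\N M$. Write
$|\gamma|=\sum\gamma_j$.

\begin{lemma}\label{lem:action}
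For $1\leq i<k$ and $l\geq1$,
\begin{align*}
 \delta_i\langle\gamma,x\rangle&=(1-\gamma_i)
   \langle\gamma+\epsilon_0-\epsilon_i,x\rangle,\\
 \delta_k\langle\gamma,x\rangle&=(|\gamma|+\mu(x)+1)
   \langle\gamma+\epsilon_0,x\rangle,\\
 \tilde\delta_l\langle\gamma,x\rangle&=\langle\gamma+\epsilon_0,\delta_lx\rangle.
\end{align*}
\end{lemma}

\begin{proof}
Differentiating $f(v)=0$ gives
$\sum_{j<k}\delta_i(a_j)v^{p^j}=-a_0v^{p^i}$ for all linear forms $v$. Hence, for
$j<k$,
\begin{equation}\label{eq:deltaa}
 \delta_ia_j=\begin{cases}-a_0&i=j,\\0&i\neq j,\ i<k,\\a_0a_j&i=k.\end{cases}
\end{equation}
For $1\leq i<k$, it follows that $\delta_i$ kills $L$ and $f(X)$, while
$\delta_kL=-a_0L$ and $\delta_kf(X)=a_0f(X)$. The derivation $\tilde\delta_l$ sends
$X$ to $f(X)^{p^l}$, so it kills $S$ and sends $\tau(X)$ to $a_0\tau(\delta_lX)$.
The Leibniz rule gives the formulae.
\end{proof}

\begin{proposition}\label{prop:tor}
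\
\begin{enumerate}
\item $\N M$ is free over $\E_k$ on the $\langle\gamma,x\rangle$, with $x$ in a
homogeneous basis, such that
$\gamma_1\equiv\dots\equiv\gamma_{k-1}\equiv\gamma_0+\mu(x)\equiv0$.
\item For $B=\E$ or $B=\E_k$, one has $\ov B\N M\cap\N_{e+1}M=\ov B\N_eM$.
\item $\Tor_1^{\E_k}(\N_pM)$ is zero in critical weights.
\item If $\Tor_1^\E(M)$ is zero in weights $\equiv k-1$, then $\Tor_1^\E(\N_pM)$ is
zero in critical weights.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:action}, applying the monomials
$\delta_1^{j_1}\cdots\delta_k^{j_k}$, $0\leq j_i<p$, to the elements in (1)
produces each basis element of $\N M$ exactly once, up to a unit. This proves (1).

The ring $I_k^p$ of $p$th powers acts on $\N_eM$ and commutes with $\E$. Let
$\tilde\E\subset I_k^p\otimes\E$ be the $\F_p$-algebra generated by
$\delta_1,\dots,\delta_k$ and the $\tilde\delta_l$. The change of generators is
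unitriangular and $\tilde\delta_l^p=0$. Thus $\tilde\E$ is a truncated polynomial
algebra on these generators, and $I_k^p\otimes\tilde\E=I_k^p\otimes\E$. By flat
base change,
\[
 \Tor_*^\E(\N_eM)\cong\Tor_*^{I_k^p\otimes\E}(I_k^p,\N_eM)\cong
 \Tor_*^{\tilde\E}(\N_eM),
\]
preserving weights. Moreover, $\E$ and $\tilde\E$ have the same decomposables, so
$\E$ may be replaced by $\tilde\E$ throughout. Each generator of $\tilde\E$ raises
the level by exactly one, which proves (2).

Let $B$ be $\E_k$ or $\tilde\E$. Its generators have level one and weight
$\equiv-1$. Hence the $\Tor$ groups are graded by level, and critical weights
occur only in levels $e\equiv0$. The minimal resolution of $\F_p$ over $B$ has
generators of level $1$ in homological degree one, and of levels $2$ and $p$ in
homological degree two. It follows that $\Tor_1^B(\N_pM)$ is zero in levels
$e\leq p$ and agrees with $\Tor_1^B(\N M)$ in levels $e\geq2p$. Now (3) follows
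from (1).

Again by (1), $\Tor_*^{\tilde\E}(\N M)$ is the homology of $\N M/\ov{\E_k}\N M$ over
the algebra generated by the $\tilde\delta_l$. By Lemma \ref{lem:action}, the
level $e$ part of its bar complex is a direct sum, indexed by
$(\gamma_1,\dots,\gamma_{k-1})$, of copies of the bar complex of $M$ over $\E$ in
weights $\equiv k-1-e$. This proves (4).
\end{proof}

\subsection{The Cartier operator}

Let $M'$ be the part of $M/\ov\E M$ on which $\mu\equiv0$. Write $x\mapsto x'$ for
the projection $M\to M'$, which is zero in the other weights. Make $M'$ a
$\PP$-module by
\[
 \theta'x'=(\theta x)',\qquad \mu(x')=\mu(x)/p .
\]
It is unstable: if $i>\|x'\|$, then $pi\geq\|x\|+1+(p-1)k$, so that $P^{pi}x=0$.

\begin{proposition}\label{prop:cartier}
Define $K:\N M\to\N M'$ by $K\langle\gamma,x\rangle=\langle\gamma/p,x'\rangle$ if
$p$ divides every $\gamma_j$, and by zero otherwise. Then
$K(\theta w)=\theta'K(w)$ for $\theta\in\PP$. In critical weights, the kernel of
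$K$ is $\ov\E\N M$.
\end{proposition}

\begin{proof}
The Cartier operator $C$ on $k$-forms over the field $\F_p(t_1,\dots,t_k)$ is
independent of coordinates \cite[Theorem 7.2]{K}. It satisfies
$C(g^p\alpha)=gC(\alpha)$. For any $p$-basis $b=(b_1,\dots,b_k)$, it sends
$b^J\,d\log b$ to $b^{J/p}\,d\log b$ if $p$ divides the multi-index $J$, and to zero
otherwise; here $d\log b=\bigwedge_i db_i/b_i$.

Define $\kappa$ on $S[a_0^{-1}]$ by $C(g\,dt)=\kappa(g)\,dt$. Then
$\kappa(\theta g)=\theta'\kappa(g)$. Indeed, by semilinearity and the Cartan
formula, it suffices to check that $\kappa(P^it^J)=0$ for $i>0$ when all entries
of $J$ lie in $[0,p-1]$. This holds because $t^j(1+t^{p-1})^j-t^j$ contains no
exponent $\equiv-1$ for $0\leq j<p$. Since $\theta\mapsto\theta'$ is a map of Hopf
algebras, $g\otimes x\mapsto\kappa(g)\otimes x'$ has the required linearity. It
remains to identify this map with $K$.

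Formula \eqref{eq:deltaa} also holds for the Euler derivation $\delta_0$. Taking
the determinant over $0\leq i,j<k$ gives
$L\det(\partial a_j/\partial t_i)=(-a_0)^k$. Thus $a=(a_0,\dots,a_{k-1})$ is a
$p$-basis, and
\[
 \langle\gamma,x\rangle\,dt=(-1)^k\sum_R a^\gamma a_0^{\mu(x)-|R|}
 a_1^{r_1}\cdots a_k^{r_k}\,d\log a\otimes P(R)x .
\]
The class $(P(R)x)'$ is zero unless $p$ divides $R$ and $\mu(x)$. Applying $C$ in
the coordinates $a$ therefore gives the formula for $K$.

In particular, $K$ kills $\ov\E\N M$. By Proposition \ref{prop:tor}(1) and the
formula for $\tilde\delta_l$, the quotient $\N M/\ov\E\N M$ is spanned in critical
weights by the $\langle p\gamma,x\rangle$, where $x$ runs through lifts of a basis
of $M'$. These map to a basis of $\N M'$.
\end{proof}

Say that $\langle\gamma,x\rangle$ is \emph{$r$-divisible} if $p^r$ divides $\mu(x)$
and every $\gamma_j$.

\begin{corollary}\label{cor:span}
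If $p^r$ divides $n$, the weight $n-1$ part of $\N_1M$ is spanned by $r$-divisible
elements, modulo $\ov\PP\N_1M$.
\end{corollary}

\begin{proof}
Use induction on $r$, the case $r=0$ being clear. For $r>0$, this part lies in
$\N_pM$, and $K$ maps it onto the weight $n/p-1$ part of $\N_1M'$. The kernel lies
in $\ov\E\N_1M$, by Propositions \ref{prop:cartier} and \ref{prop:tor}(2).
Decomposables lift to decomposables, and $(r-1)$-divisible elements lift to
$r$-divisible ones.
\end{proof}

\section{The classes $H(y)$}\label{sect:H}

\subsection{Vanishing over the reduced powers}

The integer $k\geq2$ remains fixed. An element $y$ of weight $n-1$ in an unstable
$\PP$-module satisfies $P^ny=0$, so it defines a class $P^n\otimes y$ in
$\Tor_1^\PP$. This class has weight $pn-1$, which is critical.

\begin{lemma}\label{lem:base}
Let $M$ be an unstable $\PP$-module and let $y\in\N_pM$ have weight $n-1$, where
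$p$ divides $n$ exactly once. Then $P^n\otimes y=0$ in $\Tor_1^\PP(\N_pM)$.
\end{lemma}

\begin{proof}
Put $w=P^{n-p}y$. By \eqref{eq:m3},
\begin{equation}\label{eq:base}
 (n/p)\,P^n\otimes y=P^p\otimes w-\delta_2\otimes P^{n-p-1}y .
\end{equation}
By \eqref{eq:m1}, $\delta_1^{p-1}\delta_2^{p-1}w$ is a multiple of $P(n-1,p-1)y$,
which is zero by instability. Since $\N M$ is free over $\E_k$ and $k\geq2$, it
follows that $w\in\ov{\E_k}\N M$. The level of $w$ must now be controlled.

Write $y=L^by_1$, with $b=p(p-1)-1$ and $y_1\in I_k\tau(M)$, and put
$P_iu=P^{\|u\|-i}u$. Then $w=\sum_{i=0}^{p-1}P_i(L^b)P_{p-1-i}(y_1)$. Moreover,
\[
 \sum_iP_i(L^b)T^i=L^b\prod_v(v^{p-1}+T)^b,
\]
where $v$ runs through representatives of the lines. Hence
$P_i(L^b)\in L^ba_0^{b-i}I_k$ for $i\leq b$.

If $p$ is odd, then $b>p-1$, so that $w\in\N_{p+1}M$. Proposition
\ref{prop:tor}(2) gives $w\in\ov{\E_k}\N_pM$.

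If $p=2$, then $L=a_0$, $b=1$ and $w=a_0a_1P_0y_1+a_0^2P_1y_1$. Consider
\[
 u=a_0a_2P_0y_1=\delta_1(a_1a_2P_0y_1)\ \in\ \N_2M .
\]
One has $Sq^2(a_0a_2)=a_0a_1$: for $k=2$ this reads $Sq^2a_0=a_0a_1$, and for $k>2$
it follows from $Sq^1a_0=Sq^2a_0=0$ and $Sq^2a_2=a_1$. Also $Sq^1P_0y_1=0$, and
$Sq^2P_0y_1=P_0\delta_1y_1$ lies in $a_0^2I_k\tau(M)$. Therefore
$w-Sq^2u\in\N_3M$. By \eqref{eq:m2}, $Sq^2u\in\ov{\E_k}\N M$, so Proposition
\ref{prop:tor}(2) gives $w\in Sq^2u+\ov{\E_k}\N_2M$.

Now $P^p\,\ov{\E_k}\subset\ov{\E_k}\PP$ by \eqref{eq:m2}, and
$Sq^2Sq^2=\delta_1\delta_2$. In both cases, \eqref{eq:base} therefore expresses
$P^n\otimes y$ as $\sum_{i\leq k}\delta_i\otimes w_i$, with $w_i\in\N_pM$. Since
$\sum\delta_iw_i=P^ny=0$, the class comes from $\Tor_1^{\E_k}(\N_pM)$. It is zero
by Proposition \ref{prop:tor}(3).
\end{proof}

\begin{proposition}\label{prop:descent}
Let $M$ be an unstable $\PP$-module and let $n$ have $p$-adic valuation $r\geq1$.
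If $y=\langle\gamma,x\rangle\in\N_1M$ is $r$-divisible of weight $n-1$, then
$P^n\otimes y=0$ in $\Tor_1^\PP(\N_pM)$.
\end{proposition}

\begin{proof}
The case $r=1$ is Lemma \ref{lem:base}. Suppose that $r\geq2$ and that the result
holds for $r-1$ and all unstable modules. By naturality, take $M=G(m)$ and
$x=\iota$; here $m\equiv k-1$. Put
\[
 G=\begin{cases}G(m)&\text{if }p\nmid k,\\
 \Sigma^{-1}G(m+1)&\text{if }p\mid k,\end{cases}
 \qquad G_0=\ker(G\twoheadrightarrow M).
\]
By Lemma \ref{lem:G}, $\Tor_1^\E(G)$ lies in weights $\equiv-1$ in the first case
and $\equiv-2$ in the second. In both cases Proposition \ref{prop:tor}(4) applies
to $G$. The five-term exact sequence for $\E\subset\PP$ then shows that
\begin{equation}\label{eq:inj}
 \Tor_1^\PP(\N_pG)\to\Tor_1^{\PP/\!/\E}(W),\qquad W=\N_pG/\ov\E\N_pG,
\end{equation}
is injective in critical weights.

Lift $y$ to $\tilde y=\langle\gamma,\tilde\iota\rangle\in\N_{p^2}G$, where
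$\tilde\iota$ generates $G$. The element $P^n\tilde y$ lies in $\N_{p^2}G_0$. It is
killed by $\delta_1$, because $\delta_1P^n=(n+1)P^{n+1}$ and $\Sigma\N_2G$ is
unstable. Proposition \ref{prop:tor}(1) and (2), applied to $G_0$, give
$P^n\tilde y=\sum_{i\leq k}\delta_iw_i$ with $w_i\in\N_pG_0$. Hence
\[
 \xi=P^n\otimes\tilde y-\sum_i\delta_i\otimes w_i\ \in\ \Tor_1^\PP(\N_pG)
\]
lifts $P^n\otimes y$. Its image under \eqref{eq:inj} is
$P^{n/p}\otimes[\tilde y]$.

By Propositions \ref{prop:cartier} and \ref{prop:tor}(2), $K$ identifies the
critical weight part of the image of $\N_{2p}G$ in $W$ with $\N_2G'$. The inverse
restricts to a $\PP/\!/\E$-linear map $\N_pG'\to W$, which sends $K\tilde y$ to
$[\tilde y]$. The module $G'$ is unstable, and $K\tilde y$ is $(r-1)$-divisible of
weight $n/p-1$. By induction, $P^{n/p}\otimes K\tilde y=0$ in
$\Tor_1^\PP(\N_pG')$. Thus $\xi=0$, as required.
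\end{proof}

\subsection{Application to the Singer functors}

\begin{definition}
For $y$ in an unstable $\A$-module $N$, define $H(y)\in\Tor_1^\A(N)$ by
\[
 H(y)=\begin{cases}
 Sq^{|y|+1}\otimes y& p=2,\\
 \beta^\varepsilon P^i\otimes y& p\text{ odd},\ |y|+1=2i+\varepsilon,\
 \varepsilon\in\{0,1\}.
 \end{cases}
\]
At every prime, $H(y)=\beta\otimes P_0y$ when $|y|$ is even.
\end{definition}

\begin{theorem}\label{thm:odd}
For $M\in\unst$ and $k\geq2$, the odd degree part of $\R_kM$ is spanned by
decomposables and by elements $y$ such that $H(y)=0$ in $\Tor_1^\A(\R_kM)$.
\end{theorem}

\begin{proof}
For $p=2$, $\R_kM=\N_1M$ and $n=|y|+1$ is even. The result follows from Corollary
\ref{cor:span} and Proposition \ref{prop:descent}.

Let $p$ be odd and consider an element \eqref{eq:span} with $i=1$. If some $j$
does not belong to $J$, the element is
$\pm Q_j(\tilde M_j\tilde M_Jg\St_k(x))$ by Lemma \ref{lem:mui}, hence is
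decomposable in $\R_kM$. Otherwise $x\in M_\eta$, where $k+\eta=2c+1$ with
$c=\lfloor k/2\rfloor\geq1$. By the same lemma, the element is then
$\pm u_1\cdots u_kL^{-1}a_0^{c+1}g\tau(x)$. Such elements span the image of the
$\PP$-linear map
\[
 \N_1(\Sigma^cM_\eta)=\Sigma^c\N_{c+1}M_\eta\longrightarrow\R_kM
\]
given by multiplication by $u_1\cdots u_k$. This map takes weight $n-1$ to degree
$2n-1$, so it carries $P^n\otimes y$ to $H$ of the image of $y$.

If $p\mid n$, apply Corollary \ref{cor:span} and Proposition \ref{prop:descent}.
If $p\nmid n$, then $nP^n\otimes y=P^1\otimes P^{n-1}y$. This is zero, because the
source is the suspension of an unstable $\PP$-module.
\end{proof}

\section{The chain complex in the derived category}\label{sect:complex}

\subsection{The total derived functor}

\begin{proof}[Proof of Theorem \ref{THM:image}(1)]
There are natural maps of complexes of $\A$-modules
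\[
 \dcx_\bullet N\longleftarrow\mathrm{Tot}(\dcx_\bullet F_\bullet)
 \longrightarrow\D F_\bullet .
\]
The first is a quasi-isomorphism because each $\dcx_k$ is exact. The second is one
because $\dcx_\bullet F_j$ is a resolution of $\D F_j$, by Powell's theorem. On
the subcomplex $F_\bullet=\dcx_0F_\bullet$, they restrict to the canonical maps to
$N$ and to $\D F_\bullet$.
\end{proof}

For the rest of this section, fix $M\in\unst$ with minimal free resolution
$F_\bullet$, integers $s\geq3$ and $n\geq0$, and a functional $z$ on
$\Tor^\A_{s,s+n}(M)$. Functionals are extended by zero to other degrees.

Put $X^j=\Sigma^j\dcx_\bullet\Sigma^{-j}M$ and $C^j=\Sigma^j\D\Sigma^{-j}F_\bullet$.
By construction, the isomorphisms $X^j\cong C^j$ are compatible with the maps
$X^j\subset X^{j+1}$ and $C^j\twoheadrightarrow C^{j+1}$. The cocycle
$F_s\to\Sigma^{s+n}\F_p$ representing $z$ factors across $C^s_s$. It therefore
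defines compatible functionals, also denoted $z$, on
$\Tor_s^\A(X^j)\cong\Tor_s^\A(C^j)$ for $j\leq s$.

\begin{definition}
For $0\leq k\leq s$, the submodule $\Sigma^k\R_kM\subset X^s_k$ consists of cycles.
Let $z_k$ be the composite
\[
 \Tor^\A_{s-k}(\Sigma^k\R_kM)\longrightarrow\Tor_s^\A(X^s)
 \stackrel{z}{\longrightarrow}\F_p .
\]
\end{definition}

Theorem \ref{THM:image}(1) gives $z_0=z$, and $z_s=z\ell_s^M$ by the definition of
$\ell_s^M$. The suspension $\Sigma^k$ is omitted from the notation below.

\subsection{A connecting morphism}

\begin{proposition}\label{prop:hopf}
Suppose that $\ell_s^{\Sigma M}$ is zero in degree $n+1$.
\begin{enumerate}
\item $z_s=0$ if and only if $z_{s-1}H(y)=0$ for all $y\in\R_{s-1}M$.
\item $z_{s-1}H(y)=0$ whenever $|y|$ is odd.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Phi$ be the Frobenius functor and $\lambda:\Phi\to1$ the transformation given
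by the top operation \cite[Section 2.3]{P}. The complex $C=\Sigma^{2-s}C^{s-2}$
consists of free unstable modules, so there is a short exact sequence
\[
 0\to\Phi C\stackrel{\lambda}{\to}C\to\Sigma^{2-s}C^{s-1}\to0 .
\]
Since $H_{s-1}C=\Sigma\R_{s-1}M$ is a suspension, $\lambda$ vanishes on it. This
gives an exact sequence
\[
 H_sC\to\Sigma^2\R_sM\stackrel{\Delta}{\longrightarrow}\Phi\Sigma\R_{s-1}M\to0 .
\]
The hypothesis implies that $z$ vanishes on $H_sC=\D_s(\Sigma^{1-s}\Sigma M)$.
Hence $z_s=\zeta\Delta$ for an $\A$-linear functional $\zeta$. We claim that
\[
 \zeta(\Phi\Sigma y)=\pm z_{s-1}H(y).
\]

Write $H(y)=\theta\otimes y$ as in its definition, so that $\theta$ is the top
operation on $\Sigma y$. Choose a cycle $\tilde y\in C_{s-1}$ representing
$\Sigma y$, and $\tilde w\in C_s$ with $d\tilde w=\theta\tilde y$. Then
$\zeta(\Phi\Sigma y)=z(\tilde w)$, which is, up to sign, the value of $z$ on the
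bar cycle $[\theta]\tilde y\pm\tilde w$.

Let $\hat C\subset C$ be the canonical truncation to homological degrees at least
$s-1$. There is an exact sequence
\[
 \Tor_0^\A(H_sC)\to\Tor_s^\A(\hat C)\to\Tor_1^\A(H_{s-1}C).
\]
The inclusion which defines $z_{s-1}$ factors across $X^{s-2}$, where it induces an
isomorphism on $H_{s-1}$. It thus provides a lift of $H(y)$ to
$\Tor_s^\A(\hat C)$. Up to sign, the bar cycle above is another lift. Their
difference comes from $H_sC$, on which $z$ vanishes. This proves the claim, and
hence (1).

If $y$ is decomposable of odd degree, then $\Phi\Sigma y$ is decomposable. For $p=2$
this follows from $\Phi Sq^iu=Sq^{2i}\Phi u$. For $p$ odd it follows from
$\Phi P^iu=P^{pi}\Phi u$ when $|u|$ is even, and $\Phi\beta u=P^1\Phi u$ when $|u|$
is odd. Thus $z_{s-1}H(y)=0$ for such $y$, and (2) follows from Theorem
\ref{thm:odd} with $k=s-1$.
\end{proof}

\subsection{Bockstein classes}

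\begin{proposition}\label{prop:bock}
Let $0\leq k<s$, let $g\in I_k$ have constant term $g(0)$, and let $x\in M$, of
even degree if $p$ is odd. Then
\[
 z_k\big([\beta]^{s-k}P_0(g\,\St_kx)\big)=\pm g(0)\,z\big([\beta]^sP_0^{k+1}x\big).
\]
\end{proposition}

\begin{proof}
The operation $P_0$ is multiplicative and commutes with $\tau_j$. For $p$ odd, it
kills the ideal generated by the exterior classes. For $0\leq j\leq k$, let
$g_j\in I_j$ be the restriction of $g$, and put
\[
 w_j=g_j^p\,\tau_j(P_0^{k+1-j}x)=\pm P_0\big(g_j\St_j(P_0^{k-j}x)\big).
\]
Then $w_j\in\R_jM\cap(I_j\otimes M)$ and $\beta w_j=0$. Restriction sends the
polynomial $f$ of rank $j$ to the $p$th power of that of rank $j-1$. Hence
$\res\,\tau_j=\tau_{j-1}P_0$ and $\res(w_j)=w_{j-1}$.

For $j>0$, Lemma \ref{lem:residue} shows that $\omega_jw_j\in X_j^s$ and
$d(\omega_jw_j)=\pm w_{j-1}$; also $\beta(\omega_jw_j)=w_j$. In the bar
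construction on $X^s$, the boundary of $[\beta]^{s-j+1}\omega_jw_j$ is therefore
\[
 \pm[\beta]^{s-j}w_j\pm[\beta]^{s-j+1}w_{j-1}.
\]
So $[\beta]^{s-k}w_k$ is homologous to $\pm[\beta]^sw_0$, and
$w_0=g(0)P_0^{k+1}x$.
\end{proof}

\section{The Lannes--Zarati homomorphism}\label{sect:main}

\subsection{The image}

\begin{proof}[Proof of Theorem \ref{THM:image}(2)]
Fix $n\geq0$ and suppose first that $\ell_s^{\Sigma M}$ is zero in degree $n+1$. By
Proposition \ref{prop:hopf}, a functional $z$ annihilates the image of $\ell_s^M$
if and only if $z_{s-1}(\beta\otimes P_0y)=0$ for all $y\in\R_{s-1}M$ of even
degree.

It suffices to take $y=g\,\St_{s-1}(x)$, since for $p$ odd $P_0$ kills the other
elements \eqref{eq:span} of even degree. By Proposition \ref{prop:bock}, the
condition is then that $z(b_s(x))=0$ for all $x$. The map $b_s$ is linear, so the
images of $\ell_s^M$ and $b_s$ in $\Tor_{s,s+n}^\A(M)$ have the same annihilator.
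They are therefore equal.

To remove the supposition, observe that $\R_s\Sigma^aM$ is zero below degree
$p^sa$. Thus $\ell_s^{\Sigma^aM}$ is zero in degree $n+a$ for $a\gg0$. Since $P_0$,
and hence $b_s$, vanishes on suspensions of unstable modules, the case just
treated gives the same conclusion for all $a\geq1$, by descending induction.
\end{proof}

\subsection{The classes $b_s(x)$}

For $p=2$, the calculation in the following proof is a special case of
Silverman's theorem on excess \cite{Sil}.

\begin{lemma}\label{lem:chi}
Let $M\in\unst$ and let $x\in M$ have positive degree. Then $b_3(x)=0$, except
possibly when $p=2$ and $|x|+1$ is a power of two.
\end{lemma}

\begin{proof}
For $p$ odd, assume that $|x|$ is even, since otherwise $P_0x=0$. Let $E\subset\A$
be the exterior algebra on the $Q_i$. Then $\A/\!/E\cong\PP$, with
$Sq^{2i}\mapsto P^i$ if $p=2$. The submodule $U=P_0M$ has trivial $E$-action. The
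edge map
\[
 \Tor_3^E(\F_p)\otimes U=\Tor_3^E(U)\longrightarrow\Tor_3^\A(M)
\]
kills the decomposables for the diagonal action of $\PP$.

Under conjugation, the span of the $Q_i$ is a shifted copy of $G(1)$, with $Q_i$
corresponding to $X^{p^i}$. Hence $\Tor_3^E(\F_p)$ embeds, up to a shift, in
$\F_p[X_1,X_2,X_3]$, with $[\beta]^3$ corresponding to $\iota=X_1X_2X_3$. The class
$b_3(x)$ is the image of $\iota\otimes P^{pq}P^qu$, where $u=P_0x$ and $q=|u|/2>0$.
Note that $q=|x|$ if $p=2$, and that $p\mid q$ if $p$ is odd.

Modulo decomposables, this element equals $\chi(P^q)\chi(P^{pq})\iota\otimes u$,
where $\chi$ is the conjugation of $\PP$. Since
$\sum_i\chi(P^i)X=\sum_l(-1)^lX^{p^l}$,
\[
 \chi(P^q)\chi(P^{pq})\iota=\pm\sum_{l\leq l'}
 X_1^{p^{l'_1}}X_2^{p^{l'_2}}X_3^{p^{l'_3}}.
\]
The sum is over pairs in $\mathbb{N}^3$, ordered componentwise, such that
\[
 \sum_ip^{l_i}=3+p(p-1)q,\qquad\sum_ip^{l'_i}=3+(p^2-1)q .
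\]

If $p\geq5$, the first equation modulo $p$ forces $l=0$. This contradicts $q>0$,
so the sum is empty.

If $p=3$, the first equation modulo $9$ shows that $l$ is a permutation of
$(1,a,b)$ with $a,b\geq2$. Then $3+8q=3+3^{a-1}+3^{b-1}+3^a+3^b$. Unless $a=b=2$,
this has ternary digit sum five, and there is no $l'$. If $a=b=2$, then
$l'=(2,2,2)$ occurs three times, and the sum is zero.

If $p=2$, then $l$ is a permutation of $(0,a,b)$ with $1\leq a\leq b$. Here
$q+1=2^{a-1}+2^{b-1}$ and $3+3q=2^{a-1}+2^a+2^{b-1}+2^b$. If $b\geq a+2$, there is
no $l'$. If $b=a+1$, then $l'\geq l$ forces $l'$ to be a permutation of
$(a-1,a+1,a+1)$; each occurs twice, and the sum is zero. The remaining case $a=b$
is the stated exception.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:vanishing}]
By Theorem \ref{THM:image}, it suffices to consider $b_s(x)$, where $p^s|x|=n>0$
and $|x|$ is even if $p$ is odd.

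(1) Apply Proposition \ref{prop:bock} with $k=s-3$, $g=1$ and $P_0^2x$ in place of
$x$. Since $P_0\St_k(P_0^2x)=\pm P_0^3\St_k(x)$, this gives
\[
 z(b_s(x))=\pm z_{s-3}\big(b_3(\St_{s-3}x)\big)
\]
for every $z$. The element $\St_{s-3}x$ of the unstable module $\R_{s-3}M$ has
degree $p^{s-3}|x|$. By Lemma \ref{lem:chi}, the right hand side is zero unless
$p=2$, $s=3$ and $|x|=2^j-1$.

(2) By the proof of (1), only $p=2$, $s=3$ and $|x|$ odd need be considered. In an
unstable algebra, $x^8=Sq^1w$ with $w=x^6Sq^{|x|-1}x$. Hence $[\beta]^3x^8$ is the
boundary of $[\beta]^4w$.

(3) The module $F(1)$ has basis $x,x^2,x^4,\dots$, with $|x|=1$. Let $M$ be its
quotient with basis $x,x^2,x^4,x^8$, and let $\ov M=M/\langle x^8\rangle$. There is
an exact sequence
\[
 \Tor^\A_{4,11}(\ov M)\to\Tor^\A_{3,11}(\Sigma^8\F_2)\to\Tor^\A_{3,11}(M).
\]
The group $\mathrm{Ext}_\A^{4,t}(\F_2,\F_2)$ is zero for $t=10,9,7$, that is, in
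stems $6$, $5$ and $3$ \cite[Section 3.2]{R}. The first term is therefore zero.
The non-zero class $[\beta]^3x^8$ of the middle term, dual to $h_0^3$, maps to
$b_3(x)$. Thus $b_3(x)\neq0$ for $M$ and, by naturality, for $F(1)$. By Theorem
\ref{THM:image}, this class is in the image of $\ell_3$.
\end{proof}

\begin{remark}
The counterexample can also be seen in the lambda algebra. Let $e_i$ be dual to
$x^i\in F(1)$, so that $de_{2i}=e_i\lambda_{i-1}$. Then
\begin{multline*}
 e_8\lambda_0^3+e_4(\lambda_4\lambda_0^2+\lambda_2^2\lambda_0+\lambda_1^2\lambda_2)
 +e_2(\lambda_2\lambda_4\lambda_0+\lambda_2^3+\lambda_4\lambda_1^2)\\
 +e_1(\lambda_1\lambda_2\lambda_4+\lambda_2\lambda_4\lambda_1+\lambda_5\lambda_1^2)
\end{multline*}
is a cycle. The term $e_1\lambda_1\lambda_2\lambda_4$ corresponds to the
Dyer--Lashof monomial $Q^4Q^2Q^1e_1$, dual to $\St_3(x)$. It is not determined
here whether the degrees $8(2^j-1)$ with $j\geq2$ also give exceptions.
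\end{remark}

\begin{remark}
For $p$ odd, the composite of $\ell_s^M$ with the dual of Singer's transfer is
induced by the inclusion $\R_sM\subset H^*(BV_s)\otimes M$ \cite{CN}. Theorem
\ref{THM:vanishing} therefore shows that, for $s\geq3$, every element of $\R_sM$
of positive degree is decomposable in $H^*(BV_s)\otimes M$. This is the odd
primary form of the theorem of \cite{HP}, and was conjectured in \cite{CN}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CN} P.~H. Chon and P.~B. Nhu, \emph{The cohomology of the Steenrod algebra
and the mod $p$ Lannes--Zarati homomorphism}, arXiv:1905.00819.

\bibitem{H1} N.~H.~V. Hung, \emph{Spherical classes and the algebraic transfer},
Trans. Amer. Math. Soc. \textbf{349} (1997), 3893--3910.

\bibitem{H2} N.~H.~V. Hung, \emph{On triviality of Dickson invariants in the
homology of the Steenrod algebra}, Math. Proc. Cambridge Philos. Soc.
\textbf{134} (2003), 103--113.

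\bibitem{HP} N.~H.~V. Hung and G.~Powell, \emph{The $\mathcal{A}$-decomposability of
the Singer construction}, arXiv:1606.09443.

\bibitem{HQT} N.~H.~V. Hung, V.~T.~N. Quynh and N.~A. Tuan, \emph{On the vanishing
of the Lannes--Zarati homomorphism}, C. R. Math. \textbf{352} (2014), 251--254.

\bibitem{HS} N.~H.~V. Hung and N.~Sum, \emph{On Singer's invariant-theoretic
description of the lambda algebra: a mod $p$ analogue}, J. Pure Appl. Algebra
\textbf{99} (1995), 297--329.

\bibitem{HT} N.~H.~V. Hung and N.~A. Tuan, \emph{The generalized algebraic
conjecture on spherical classes}, Manuscripta Math. \textbf{162} (2020), 133--157.

\bibitem{K} N.~M. Katz, \emph{Nilpotent connections and the monodromy theorem},
Publ. Math. IH\'ES \textbf{39} (1970), 175--232.

\bibitem{LZ} J.~Lannes and S.~Zarati, \emph{Sur les foncteurs d\'eriv\'es de la
d\'estabilisation}, Math. Z. \textbf{194} (1987), 25--59.

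\bibitem{Mi} J.~Milnor, \emph{The Steenrod algebra and its dual}, Ann. of Math.
\textbf{67} (1958), 150--171.

\bibitem{Mu} H.~M\`ui, \emph{Cohomology operations derived from modular
invariants}, Math. Z. \textbf{193} (1986), 151--163.

\bibitem{O} OpenAI, \emph{The stable Hurewicz image of the sphere at two}, preprint,
25 September 2026, \url{https://github.com/openai/math}.

\bibitem{P} G.~Powell, \emph{On the derived functors of destabilization at odd
primes}, arXiv:1101.0226.

\bibitem{P2} G.~Powell, \emph{On the derived functors of destabilization and of
iterated loop functors}, arXiv:1503.08620.

\bibitem{R} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of
spheres}, Academic Press, 1986.

\bibitem{S} L.~Schwartz, \emph{Unstable modules over the Steenrod algebra and
Sullivan's fixed point set conjecture}, University of Chicago Press, 1994.

\bibitem{Sil} J.~H. Silverman, \emph{Hit polynomials and conjugation in the dual
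Steenrod algebra}, Math. Proc. Cambridge Philos. Soc. \textbf{123} (1998),
531--547.

\bibitem{Si} W.~M. Singer, \emph{Invariant theory and the lambda algebra}, Trans.
Amer. Math. Soc. \textbf{280} (1983), 673--693.

\bibitem{W} R.~M.~W. Wood, \emph{Steenrod squares of polynomials and the Peterson
conjecture}, Math. Proc. Cambridge Philos. Soc. \textbf{105} (1989), 307--309.

\bibitem{Z} S.~Zarati, \emph{D\'eriv\'es du foncteur de d\'estabilisation en
caract\'eristique impaire et applications}, Th\`ese d'\'Etat, Universit\'e
Paris-Sud, 1984.

\end{thebibliography}

\end{document}
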